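\documentclass[a4paper,12pt,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theorem*}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{setup}[theorem]{Set-up}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\fX}{\mathfrak{X}}
\newcommand{\fY}{\mathfrak{Y}}
\newcommand{\fV}{\mathfrak{V}}
\newcommand{\fS}{\mathfrak{S}}
\DeclareMathOperator{\mld}{mld}
\DeclareMathOperator{\codim}{codim}
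\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\ev}{ev}

\title[$\Q$-factoriality and minimal log discrepancies]{$\Q$-factoriality of singularities with large minimal log discrepancy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the local analogue, for arbitrary klt singularities, of Mukai's conjecture that Fano manifolds of large index have Picard number one. Let $(X,\Delta)$ be a complex klt pair and let $\eta$ be a generic point of the locus where a given Weil divisor is not $\Q$-Cartier. We show that
$$
\mld_\eta(X,\Delta)\le\Big\lfloor\frac{\codim\eta+1}{2}\Big\rfloor .
$$
The bound is attained in every codimension at least three. It yields a version of Grothendieck's parafactoriality theorem, up to torsion, in which a lower bound on discrepancies replaces the complete intersection hypothesis.
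\end{abstract}

\maketitle

\section{Introduction}

A klt singularity is expected to behave like the vertex of a cone over a Fano variety. If $V$ is a Fano manifold with $-K_V\sim rL$, and $x\in X$ is the vertex of the cone over $(V,L)$, the invariants are related as follows:
\begin{center}
\begin{tabular}{|c|c|}
\hline
The Fano manifold $V$ & The singularity $x\in X$\\
\hline
$\dim V+1$ & $\dim X$\\
\hline
the integer $r$ & the minimal log discrepancy $\mld_x(X)$\\
\hline
Picard number one & $\Q$-factoriality\\
\hline
\end{tabular}
\end{center}
Each theorem on Fano manifolds of large index thus poses a problem about singularities of large minimal log discrepancy. For instance, the bound $r\le\dim V+1$ corresponds to Shokurov's conjectural bound $\mld_x(X)\le\dim X$. We consider the next classical statement, which was conjectured by Mukai and proved by Wi\'sniewski.

\begin{theorem*}[\cite{Wis90}]
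A Fano manifold $V$ whose index is greater than $\frac12\dim V+1$ has Picard number one.
\end{theorem*}

The local problem is whether a klt singularity is $\Q$-factorial once its minimal log discrepancy exceeds $\frac12(\dim X+1)$. It cannot be reduced to cones by a degeneration, because the minimal log discrepancy may drop in the limit. In this article we solve it in every dimension. The singularity need not be isolated, and a boundary is allowed.

\begin{theorem}[also Theorem \ref{thm:main}]\label{intro1}
Let $(X,\Delta)$ be a complex klt pair and $D$ a Weil divisor on $X$. Let $\eta$ be the generic point of an irreducible component of the locus where $D$ is not $\Q$-Cartier. Then
$$
\mld_\eta(X,\Delta)\le\Big\lfloor\frac{\codim\eta+1}{2}\Big\rfloor .
$$
\end{theorem}

This gives a numerical criterion for $\Q$-factoriality.

\begin{theorem}[also Theorem \ref{thm:criterion}]\label{intro2}
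Let $(X,\Delta)$ be a complex klt pair. Assume that
$$
\mld_\eta(X,\Delta)>\Big\lfloor\frac{\codim\eta+1}{2}\Big\rfloor
$$
for every scheme point $\eta\in\Sing X$ of codimension at least three. Then every variety \'etale over $X$ is $\Q$-factorial.
\end{theorem}

The bound is optimal in each codimension (Example \ref{ex:sharp}). On the topological side, the theorems force the second Betti number of the link of an isolated singularity to vanish when its minimal log discrepancy is large. On the projective side, they return Wi\'sniewski's theorem, now for klt log Fano pairs. We make no claim about torsion in the local class group, and we do not classify the cases of equality.

Apart from cones, the closest earlier result is Grothendieck's theorem that a complete intersection local ring of dimension at least four is parafactorial \cite[Expos\'e XI]{SGA2}. The stronger generalized Mukai conjecture for Fano manifolds is the subject of the recent preprint \cite{OAI26}. For isolated Fano cone singularities, Li and Zhou \cite{LZ25} bound the minimal log discrepancy by the dimension using orbifold curves. We know of no earlier criterion of the above kind for general klt singularities.

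\subsection*{Outline of the paper}
Section 2 collects the background on pairs, orbifolds and free curves.

The proof of Theorem \ref{intro1} studies the small modification of $X$ on which $D$ becomes relatively ample. If its fibre over $\eta$ has dimension $d$, we establish the two inequalities
$$
\mld_\eta(X,\Delta)\le d+1,\qquad \mld_\eta(X,\Delta)\le\codim\eta-d .
$$
Bounds of this shape were predicted by Shokurov \cite{Sho02}. We obtain both by counting parameters of holomorphic discs.

In Section 3 we construct the discs. They come from maps $(\C^2,0)\to X$ which meet the singular locus only at the origin. There are three steps.
\begin{enumerate}
\item We start from the free curves of higher genus of Jovinelly, Lehmann and Riedl \cite{JLR25}, and break off rational curves by Mori's method \cite{Mor79}. To control their contact with the boundary we use a gluing argument modelled on Forstneri\v c's gluing of sprays \cite[Chapter 5]{For17}.
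\item We move these curves off the exceptional divisors of a resolution, by induction on the dimension. This gives free rational curves in the orbifold locus of a log Fano pair. For surfaces this circle of questions goes back to Keel and McKernan \cite{KM99}; see \cite{LT26} for recent work on Fano orbifolds.
\item We thicken such a curve on a Koll\'ar component to a surface germ.
\end{enumerate}

In Section 4 we count parameters and prove the main theorems. We use a finite-dimensional family of discs, in the spirit of Grinberg--Kazhdan and Drinfeld \cite{GK00,Dri02}. Log discrepancies appear in it as codimensions, as in the work of Ein, Musta\c t\u a and Yasuda on jets \cite{EMY03}.

Section 5 contains the examples and applications.

\section{Preliminaries}

All varieties are quasi-projective over $\C$. An open subset is \emph{big} if its complement has codimension at least two.

\subsection{Singularities of pairs}
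A pair $(X,\Delta)$ consists of a normal variety and an effective $\Q$-divisor such that $K_X+\Delta$ is $\Q$-Cartier.

\begin{definition}[Minimal log discrepancies]
Write $a(F)$ for the log discrepancy of a prime divisor $F$ over $X$ with respect to $(X,\Delta)$. For a scheme point $\eta$, the number $\mld_\eta(X,\Delta)$ is the infimum of $a(F)$ over all $F$ with centre $\overline{\{\eta\}}$. For a closed subset $Z$, the number $\mld_Z(X,\Delta)$ is the infimum over all $F$ with centre contained in $Z$.
\end{definition}

\begin{lemma}\label{lem:shrink}
Let $(X,\Delta)$ be klt and $Z=\overline{\{\eta\}}\ne X$. On every sufficiently small neighbourhood of $\eta$ we have $\mld_Z(X,\Delta)=\mld_\eta(X,\Delta)$.
\end{lemma}

\begin{proof}
Take a log resolution on which the preimage of $Z$ is a divisor, and remove from $X$ the images of its components which do not dominate $Z$. Any $F$ centred in $Z$ is then centred in one of the remaining components $E$. As the pair is klt, $a(F)\ge a(E)\ge\mld_\eta(X,\Delta)$.
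\end{proof}

\begin{theorem}[\cite{BCHM}, {\cite[Theorem 92]{Kol10}}, {\cite[Lemma 1]{Xu14}}]\label{thm:mmp}
Let $(X,\Delta)$ be klt.
\begin{enumerate}
\item There is a small projective birational morphism $X'\to X$ with $X'$ $\Q$-factorial.
\item For a Weil divisor $D$, the algebra $\bigoplus_{m\ge0}\OO_X(mD)$ is finitely generated. Its $\Proj$ is a small modification of $X$ on which the transform of $D$ is $\Q$-Cartier and relatively ample.
\item If $\Delta=0$, $\dim X\ge2$ and $x\in X$ is a closed point, there is a projective birational morphism $V\to X$, an isomorphism away from $x$, whose fibre over $x$ is supported on a prime divisor $S$ such that $(V,S)$ is plt and both $-S$ and $-(K_V+S)$ are relatively ample.
\end{enumerate}
\end{theorem}

The divisor $S$ in (3) is called a Koll\'ar component.

\subsection{The orbifold of a pair}

\begin{definition}
A $\Q$-divisor is \emph{standard} if it has the form $B=\sum(1-\frac1{m_j})B_j$ with positive integers $m_j$. The \emph{orbifold locus} of $(X,B)$ is the open set where $X$ is \'etale locally the quotient of a smooth variety by a faithful action of a finite group with branch divisor $B$. These charts define a smooth Deligne--Mumford stack, which we denote by $[X,B]$.
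\end{definition}

Over the simple normal crossing locus, $[X,B]$ is obtained by taking the $m_j$-th root of each $B_j$. A map from a smooth curve to that locus, with image not in $\Supp B$, lifts to $[X,B]$ if and only if the pullback of each $B_j$ is divisible by $m_j$.

\begin{lemma}\label{lem:adj}
Let $(V,S+B)$ be plt, where $S$ is a prime divisor and $B$ is standard. Let $B_S$ be the different of $B$ on $S$. Then $B_S$ is standard and $(S,B_S)$ is klt. Along a big open subset of $S$ the following hold.
\begin{enumerate}
\item $S$ lies in the orbifold locus of $(V,B)$. Its reduced preimage $\fS\subset[V,B]$ is a smooth divisor, isomorphic to $[S,B_S]$.
\item For $M\ge1$, the stack $\fV_M=[V,B+(1-\frac1M)S]$ is the $M$-th root stack of $[V,B]$ along $\fS$. We write $\fS_M$ for the reduced preimage of $S$ in $\fV_M$.
\item A map $\rho:\PP^1\to\fS$ with $\deg\rho^*\OO(\fS)=-M$ lifts to $\fS_M$, and for the lift there is an exact sequence
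\begin{equation}\label{eq:normal}
0\to\rho^*T_{\fS}\to\rho^*T_{\fV_M}\to\OO_{\PP^1}(-1)\to0 .
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
We use adjunction and the classification of plt surface germs \cite[Chapters 16, 17]{Kol92}. The nonzero coefficients of $B$ are at least $\frac12$. Hence, at a general point of a prime divisor of $S$, the pair has the local form
$$
\Big(\C^2_{x,y}/\tfrac1r(1,a),\ (x=0)+(1-\tfrac1m)(y=0)\Big)\times\C^{\dim V-2},\qquad \gcd(a,r)=1,
$$
and the coefficient of $B_S$ is $1-\frac1{rm}$. A chart of $[V,B]$ has coordinates $(x,y^{1/m})$. Its group has order $rm$ and acts faithfully on $(x=0)$. This gives (1) and (2).

A lift in (3) amounts to an $M$-th root of $\rho^*\OO(\fS)$, and we take $\OO(-1)$. It is the pullback of the normal bundle of $\fS_M$. Since $\fS_M\to\fS$ is \'etale, we get \eqref{eq:normal}.
\end{proof}

\subsection{Free curves}
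In this subsection $\fX$ is a smooth connected Deligne--Mumford stack with quasi-projective coarse space.

\begin{definition}
A nonconstant map $f:C\to\fX$ from a smooth projective curve of genus $g$ is \emph{free} if every nonzero quotient bundle of $f^*T_\fX$ has slope at least $2g$.
\end{definition}

In this case $f^*T_\fX$ is globally generated and has no $H^1$. It is ample when $g\ge1$. The next facts are proved as for varieties \cite[II.1, II.3]{Kol96}, using the algebraicity of Hom stacks \cite{Ols06}.

\begin{lemma}\label{lem:free}
\begin{enumerate}
\item The deformations of a free curve cover a dense open subset of $\fX$. A general one is free, avoids a given closed subset of codimension at least two, and is transverse to a given reduced divisor.
\item A nonconstant map $\PP^1\to\fX$ through a very general point is free.
\item If $f:C_0\to\fX$ is a map from a projective nodal curve with $H^1(C_0,f^*T_\fX)=0$, then $f$ deforms along any smoothing of $C_0$.
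\end{enumerate}
\end{lemma}

By (1), the existence of a free rational curve is not affected by passing to a big open substack.

\begin{theorem}[{\cite[Theorem 1.3]{JLR25}}]\label{thm:jlr}
The smooth locus of a klt Fano variety of positive dimension contains a free curve of some genus.
\end{theorem}

\section{Smooth surface germs on klt singularities}

The count in Section 4 needs a disc through the singular point which is a limit of discs in the smooth locus. The goal of this section is the following existence statement.

\begin{theorem}\label{thm:germ}
Let $(X,\Delta)$ be a klt pair of dimension at least two, $x\in X$ a closed point, $W\subset X$ a closed subset of codimension at least two, and $h$ a nonzero regular function near $x$. Then there is a holomorphic germ $\varphi:(\C^2,0)\to(X,x)$ with $\varphi^{-1}(W)\subset\{0\}$ and $\varphi^*h\neq0$.
\end{theorem}

It will be deduced from a projective statement, applied to a Koll\'ar component.

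\begin{proposition}\label{prop:curve}
Let $(X,B)$ be a projective klt pair of dimension $n\ge1$, with $B$ standard and $-(K_X+B)$ ample. Then $[X,B]$ contains a free rational curve.
\end{proposition}

\subsection{Rational curves on a resolution}

\begin{setup}\label{setup:res}
Let $(X,B)$ be as in Proposition \ref{prop:curve}. Let $X^\circ$ be the big open set where $X$ and $\Supp B$ are smooth, and put $\fX=[X^\circ,B]$. Fix a log resolution $Y\to X$ which is an isomorphism over $X^\circ$. Denote its exceptional divisors by $E_1,\dots,E_l$, write $B$ also for the strict transforms of $B$, and put $\Theta=\Supp B\cup\bigcup E_i\subset Y$.
\end{setup}

\begin{lemma}\label{lem:family}
There are a smooth projective curve $C$, points $c,c'\in C$, a smooth variety $H$ and a morphism $\Phi:C\times H\to\fX$ such that evaluation at $(c,c')$ gives a dominant map $H\to X\times X$, unless $\fX$ already contains a free rational curve.
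\end{lemma}

\begin{proof}
Put $L=-(K_X+B)$ and consider the projective orbifold cone
$$
\overline X=\Proj\bigoplus_{k\ge0}\bigoplus_{i=0}^kH^0(X,\lfloor iL\rfloor).
$$
It is a klt Fano variety, and $-K_{\overline X}$ is $\Q$-linearly equivalent to twice the divisor at infinity (cf.\ \cite{Kol04}). The divisor $L$ defines a line bundle on $\fX$, and the stabilizers act faithfully on its fibres. So the total space of this bundle has stabilizers only in codimension two, and a big open subset of $\overline X$ is an open substack of it.

By Theorem \ref{thm:jlr} and Lemma \ref{lem:free}(1), this open subset contains a free curve. Its projection $f:C\to\fX$ is nonconstant because the fibres are affine, and free because the projection is smooth. If $C$ is rational we are done. Otherwise $f^*T_\fX$ is ample.

Choose $c\ne c'$ and spread everything out over a finitely generated subring $A\subset\C$ in which the orders of the stabilizers are invertible. At a suitable closed point of $\Spec A$ the bundle $f^*T_\fX$ remains ample. Compose the reduction of $f$ with a high power of the Frobenius endomorphism of the curve over the finite residue field. The minimal slope tends to infinity with the power, so the resulting map $f_1$ satisfies
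$$
H^1\big(f_1^*T_\fX(-c-c')\big)=0 .
$$
This condition is open, and it implies that $\Hom_A(C,\fX)$ is smooth over $A$ at $f_1$. It is therefore satisfied by a map $C\to\fX$ over $\C$. At that map the Hom stack is smooth and evaluation at $(c,c')$ is a submersion. Take for $H$ a connected smooth chart.
\end{proof}

\begin{lemma}\label{lem:glue}
For all positive integers $M_1,\dots,M_l$, the stack $\fY=[Y,B+\sum(1-\frac1{M_i})E_i]$ contains a free rational curve.
\end{lemma}

\begin{proof}
As $\fX$ is open in $\fY$, we may assume that we have the family $\Phi$ of Lemma \ref{lem:family}.

\textbf{Step 1: A degenerating family of discs.} Let $\kappa$ be an algebraic closure of $\C(X)$ and $\xi\in Y(\kappa)$ the generic point. There is a smooth affine curve $T\to H_\kappa$ along which the value at $c$ equals $\xi$ and the value at $c'$ varies. Let $\overline T$ be its smooth completion. By the rigidity lemma, the rational map $C\times\overline T\dashrightarrow Y_\kappa$ is undefined at some point $(c,t_0)$.

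Resolve it by blowing up points. The exceptional curve over $(c,t_0)$ is connected and is not contracted, and its image contains $\xi$. So one of its components $\Gamma$ maps onto a curve through $\xi$. Let $u$ be a local parameter of $C$ at $c$. By the Puiseux description of divisorial valuations \cite[Chapter 4]{FJ04}, after extracting a root $s$ of a local parameter at $t_0$, the valuation of $\Gamma$ is induced, up to scaling, by the $s$-adic valuation under a substitution
$$
u=b(s)+s^kz,\qquad b\in s\kappa[s],\quad k\ge1 .
$$

These data are defined over a finite extension of $\C(X)$, which is the function field of a smooth variety $P$. Substituting into $\Phi$ we obtain a meromorphic map $F(s,z,p)$ to $Y$ with the following properties.
\begin{itemize}
\item For $p$ near a general point of $P$, for $z$ in any fixed bounded set, and for $s\ne0$ small, $F$ is holomorphic and lifts to $\fX$.
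\item The restriction $G(z,p)=F(0,z,p)$ is a rational map $\PP^1\times P\dashrightarrow Y$, nonconstant in $z$. It is dominant, since the image of $\Gamma$ contains $\xi$.
\end{itemize}
We add translations of $z$ to the parameters $p$. Then $\partial_pG$ is generically surjective.

\textbf{Step 2: Choice of a circle.} Let $y=(y_1,\dots,y_n)$ be a transcendence basis of $\C(Y)$. Fix a general $p_0\in P$, and identify a neighbourhood of it with a small ball in $\C^N$. The map $G$ is holomorphic near $\PP^1\times\{p_0\}$. For $r$ large, and after shrinking the ball, we have:
\begin{enumerate}
\item $F$ is holomorphic near $\{s=0,\ |z|=r,\ p=p_0\}$;
\item $G(z,p)\notin\Theta$ for $r\le|z|<\infty$ and all $p$ in the ball;
\item for $|z|=r$, the map $y$ is \'etale at $G(z,p_0)$, and a fixed $n\times n$ minor of $J(z)=\partial_p(y\circ G)(z,p_0)$ does not vanish.
\end{enumerate}
Indeed, (1) and (3) fail for only finitely many $z$. For (2), since $p_0$ is general, the only component of $G^{-1}(\Theta)$ which can pass through $(\infty,p_0)$ is $\{z=\infty\}$.

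\textbf{Step 3: Gluing.} Let $\mathcal A$ be the Banach algebra of absolutely convergent Fourier series on $|z|=r$. Let $\mathcal A^+$ and $\mathcal A^-$ consist of the functions extending holomorphically to the inside and to the outside of the circle in $\PP^1$. For small $s$, and for $\alpha\in(\mathcal A^+)^N$ and $\beta\in(\mathcal A^-)^N$ near the constant $p_0$, put
$$
\Psi(s,\alpha,\beta)=\Big(y\big(F(s,z,\alpha(z))\big)-y\big(G(z,\beta(z))\big),\ y\big(G(r,\beta(r))\big)\Big)\in\mathcal A^n\times\C^n .
$$
The derivative in $(\alpha,\beta)$ at $(0,p_0,p_0)$ is
$$
(\dot\alpha,\dot\beta)\mapsto\big(J(\dot\alpha-\dot\beta),\ J(r)\dot\beta(r)\big).
$$
It has a bounded right inverse. Indeed, $J$ has a right inverse over $\mathcal A$ by (3), we have $\mathcal A=\mathcal A^++\mathcal A^-$, and the second entry can be adjusted by adding one constant to both $\dot\alpha$ and $\dot\beta$.

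Let $q\in Y$ be a very general point close to $G(r,p_0)$. By the implicit function theorem, for small $s\neq0$ the equation $\Psi(s,\alpha,\beta)=(0,y(q))$ has a solution near $(p_0,p_0)$. As $y$ is \'etale along the circle, the two formulas
$$
g(z)=\begin{cases}F(s,z,\alpha(z)),&|z|\le r,\\ G(z,\beta(z)),&|z|\ge r,\end{cases}
$$
agree on it. They define a holomorphic map $g:\PP^1\to Y$ through $q$, which is nonconstant since it is close to $G(\cdot,p_0)$ on the circle.

Inside the circle $g$ lifts to $\fX$. Outside, it can meet $\Theta$ only at $\infty$, by (2). Compose $g$ with $z\mapsto z^M$, where $M$ is divisible by all the $m_j$ and $M_i$. The composite lifts to $\fY$, and it is free by Lemma \ref{lem:free}(2).
\end{proof}

\subsection{Moving curves off the exceptional divisors}

\begin{lemma}\label{lem:remove}
In the situation of Lemma \ref{lem:adj}, suppose that $\fS$ contains a free rational curve $\rho$ with $\deg\rho^*\OO(\fS)=-M$. If $\fV_M$ contains a free rational curve, then so does $\fV_M\setminus\fS_M$.
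\end{lemma}

\begin{proof}
Let $f:C\cong\PP^1\to\fV_M$ be free. After a deformation, it meets $\fS_M$ transversally, and only at points lying on free deformations of $\rho$. Suppose that there is such an intersection point $o\in C$. Attach at $o$ a lift $\rho:R\cong\PP^1\to\fS_M$ of one of these deformations, and let $\mathcal T$ be the pullback of $T_{\fV_M}$ to $C\cup R$. We have $H^1(C,\mathcal T|_C(-o))=0$, and $H^1(R,\mathcal T|_R)=0$ by \eqref{eq:normal}. Hence $H^1(\mathcal T)=0$, and the map deforms to a map $f':\PP^1\to\fV_M$.

Let $o'\in C$ be a general point. Every vector in $\mathcal T_{o'}$ is the value of a section of $\mathcal T|_C$. By transversality we can make this section tangent to $\fS_M$ at $o$, by subtracting the image under $df$ of a vector field on $C$ vanishing at $o'$. It then extends over $R$, because $\rho^*T_\fS$ is globally generated. So $\mathcal T$ is generated by global sections at $o'$. These sections deform, since $H^1(\mathcal T)=0$. Thus $f'^*T_{\fV_M}$ is generically generated, and $f'$ is free.

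The curve $f'$ is not contained in $\fS_M$, and its intersection number with $\fS_M$ is one less than that of $f$. We repeat the construction until this number is zero.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:curve}]
We argue by induction on $n$, in the notation of Set-up \ref{setup:res}. If $l=0$, as happens for $n=1$, Lemma \ref{lem:glue} suffices.

Over $X$, the divisor $K_Y+B+\sum E_i$ is $\Q$-linearly equivalent to $\sum a(E_i)E_i$, with all $a(E_i)>0$. So a minimal model program for it over $X$ contracts exactly the $E_i$, and ends with a small modification of $X$ \cite[Theorem 3.4]{Bir12}. All the intermediate pairs are $\Q$-factorial and dlt. Number the divisors in the order in which they are contracted, and let $V_i\to V_i'$ be the step contracting $E_i$.

There is an $M_0$ such that, for every $i$ and all $M_{i+1},\dots,M_l\ge M_0$, the pair
$$
(V_i,E_i+B^{(i)}),\qquad B^{(i)}=B+\sum_{k>i}\big(1-\tfrac1{M_k}\big)E_k ,
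$$
is plt with log canonical divisor anti-ample over $V_i'$. We choose $M_l,M_{l-1},\dots,M_1\ge M_0$ in this order.

Suppose that $M_k$ has been chosen for $k>i$, and let $\mathfrak E_i\subset[V_i,B^{(i)}]$ be the divisor given by Lemma \ref{lem:adj}. A general fibre of the Stein factorization of $E_i\to V_i'$, with the restriction of the different, is a klt log Fano pair with standard boundary. Its dimension lies between $1$ and $n-1$. By induction its orbifold contains a free rational curve. As the normal bundle of a general fibre is trivial, this gives a free rational curve in $\mathfrak E_i$. Its degree on $\OO(\mathfrak E_i)$ is negative, since $-E_i$ is ample over $V_i'$. After composing with a finite self-map of $\PP^1$, this degree equals $-M_i$ for some $M_i\ge M_0$. This defines $M_i$.

Equip every model in the program with the transform of $B+\sum(1-\frac1{M_i})E_i$. The orbifold of $Y$ contains a free rational curve by Lemma \ref{lem:glue}. This property passes through each flip by Lemma \ref{lem:free}(1), and through each divisorial contraction by Lemma \ref{lem:remove}. The last model is isomorphic to $(X,B)$ in codimension one, so $[X,B]$ has the property as well.
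\end{proof}

\subsection{The construction of the germ}

\begin{proof}[Proof of Theorem \ref{thm:germ}]
Passing to a small $\Q$-factorialization and to an affine neighbourhood of a point over $x$, we may assume that $X$ is affine and $\Delta=0$. We may also assume $x\in W$.

Let $S\subset V\to X$ be a Koll\'ar component over $x$. The strict transform of $W$ meets $S$ in a subset of codimension at least two in $S$. By Proposition \ref{prop:curve} and Lemmas \ref{lem:adj} and \ref{lem:free}, there is a free curve $\rho:\PP^1\to\fS$ which avoids this subset and is not contained in the strict transform of $(h=0)$. Let $-M<0$ be its degree on $\OO(\fS)$, and lift it to $\fS_M\subset\fV_M$.

Identify $\PP^1$ with the exceptional curve $R$ of the blow-up $\Sigma$ of $\C^2$ at the origin. We extend $\rho$ to the infinitesimal neighbourhoods of $R$ in $\Sigma$. Since $\Sigma$ retracts onto $R$, first order extensions correspond to homomorphisms $\OO(-1)\to\rho^*T_{\fV_M}$. The sequence \eqref{eq:normal} splits because $\rho^*T_\fS$ is globally generated, and we use a splitting. The further obstructions lie in $H^1(\rho^*T_{\fV_M}\otimes\OO(k))$ with $k\ge2$, and these groups vanish. We obtain a map from the formal completion of $\Sigma$ along $R$ to $\fV_M$, under which $\fS_M$ pulls back to $R$.

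Its composite with the map to $X$ is given by a homomorphism $\hat\varphi^*:\OO(X)\to\C[[s,t]]$. Near the image of $\rho$, the preimage of $W$ is supported on $\fS_M$. So the ideal of $W$ generates on the formal completion an ideal containing a power of the ideal of $R$. By properness of the blow-up of $\Spec\C[[s,t]]$, it generates an $(s,t)$-primary ideal of $\C[[s,t]]$. Near a general point of $\rho(R)$, the function $h$ is a unit times a power of the equation of $\fS_M$, so $\hat\varphi^*h\ne0$.

Both properties depend only on a finite jet of $\hat\varphi$, the first by Nakayama's lemma. By Artin approximation \cite{Art68} there is a convergent germ $\varphi$ with that jet.
\end{proof}

\section{Proof of the main theorems}

We first bound minimal log discrepancies by the number of sections needed to generate a divisorial sheaf away from a closed set.

\begin{setup}\label{setup:count}
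Let $(X,\Delta)$ be an affine klt pair of dimension $n$, let $Z\subset X$ be closed of codimension at least two, and put $W=Z\cup\Sing X$. Let $\LL$ be a reflexive sheaf of rank one, invertible on $X\setminus Z$. Let $s_1,\dots,s_k$ be sections which generate $\LL$ on $X\setminus Z$.
\end{setup}

For a germ $\varphi:(\C^2,0)\to X$ with $\varphi^{-1}(W)\subset\{0\}$, the sheaf $(\varphi^*\LL)^{\vee\vee}$ is invertible. We call such a germ \emph{based} if all the $\varphi^*s_i$ vanish at the origin as sections of this line bundle. This forces $\varphi(0)\in Z$.

\begin{proposition}\label{prop:count}
In Set-up \ref{setup:count}, assume that for every nonzero $h\in\OO(X)$ there is a based germ $\varphi$ with $\varphi^*h\ne0$. Then $\mld_Z(X,\Delta)\le k$.
\end{proposition}

\begin{proof}
Put $a=\mld_Z(X,\Delta)$. Embed $X$ in an affine space and choose a finite surjection $\pi:X\to\C^n$. Let $\omega$ be the pullback of the standard volume form and $R=\operatorname{div}\omega\ge0$. Then $R+\Delta$ is $\Q$-Cartier. Take a resolution $\mu:Y\to X$ on which $\mu^{-1}(Z)$ is a divisor, together with a simple normal crossing divisor $E=\sum E_j$ containing $\mu^{-1}(Z)$, the exceptional locus and the transform of $\Delta$. Then
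\begin{equation}\label{eq:disc}
\operatorname{div}(\mu^*\omega)+E=\mu^*(R+\Delta)+\sum a(E_j)E_j .
\end{equation}
We may assume $s_1\ne0$. Fix a nonzero function $h$ vanishing on $W$, on $R$, on $\mu(E)$ and on the divisor of $s_1$.

Among the based germs with $\varphi^*h\neq0$, choose one for which the multiplicity $e$ of $\varphi^*h$ at the origin is \emph{minimal}. Take linear coordinates $(s,t)$ such that $h$ has order $e$ along $\gamma(t)=\varphi(0,t)$. Let $\DD$ be the open unit disc. After rescaling, $\varphi$ is defined near $\{0\}\times\overline\DD$, the function $h\circ\gamma$ vanishes on $\overline\DD$ only at $0$, and a multiple of $R+\Delta$ is principal near $\gamma(\overline\DD)$. Let $w$ be the intersection number of $\gamma$ with $R+\Delta$, and fix an integer $m\ge w+a$.

\textbf{Step 1: A finite-dimensional family of discs.} Let $\Pi\cong\C^{nm}$ be the space of polynomial maps $\C\to\C^n$ of degree less than $m$. The map $\pi$ is \'etale along $\gamma(\partial\DD)$. So for small $q=(s,p)\in\C\times\Pi$, the map
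$$
t\mapsto\pi(\varphi(s,t))+p(t)
$$
has a unique lift to $X$ close to $\gamma$ on a fixed thin annulus around $\partial\DD$, and the lift depends holomorphically on $q$. Let $Q_0$ be the set of $q$ for which it extends to a holomorphic disc $f_q$ in $X$. This set is defined by the vanishing of the negative Laurent coefficients of the lift, so it is an analytic germ. Cauchy's formula gives a holomorphic map $\ev:Q_0\times\DD\to X$.

By Rouch\'e's theorem, after shrinking $Q_0$, each $h\circ f_q$ has exactly $e$ zeros in $\overline\DD$, all with $|t|<\frac12$, and each $f_q$ has intersection number $w$ with $R+\Delta$. Call $q$ \emph{good} if $f_q$ avoids $W$. The points which are not good form an analytic subset, since $\ev^{-1}(W)$ is finite over $Q_0$. The points $(s,0)$ with $s\ne0$ are good.

\textbf{Step 2: A lower bound for the dimension.} Let $q$ be good. The continuous maps $\overline\DD\to X\setminus\Sing X$ which are holomorphic on $\DD$ form a complex Banach manifold, whose tangent space at $f$ consists of the sections of $f^*T_X$ of the same class \cite{For07}. Consider the holomorphic map
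$$
(f,s,p)\mapsto\pi\circ f-\pi\circ\varphi(s,\cdot)-p .
$$
Its derivative in $f$ at $f_q$ is $d\pi$. The determinant of $d\pi$ along $f_q$ has no zero on the circle and $R\cdot f_q\le w$ zeros inside. So the map is Fredholm of index at least $nm+1-w$, and its zero set has at least this dimension. Near $(f_q,q)$ the zero set injects into $Q_0$. Hence $\dim_qQ_0\ge nm+1-w$.

The germ $Q_0$ has finitely many irreducible components. So one of them contains the curve $\{p=0\}$ and satisfies this bound. Let $Q$ be its normalization and $o\in Q$ the base point. Then
\begin{equation}\label{eq:lower}
\dim Q\ge nm+1-w ,
\end{equation}
and the good points form a dense Zariski open subset $Q^\circ\subset Q$.

\textbf{Step 3: The sections become functions.} The open set $\Omega=(Q\times\DD)\setminus\ev^{-1}(W)$ is big, and $\ev^*\LL$ is a line bundle on it. For $q\in Q^\circ$, let $P_q(t)$ be the monic polynomial whose divisor is that of $f_q^*s_1$. Its roots satisfy $|t|<\frac12$. Its coefficients are thus bounded holomorphic functions on $Q^\circ$, and they extend to $Q$ by normality.

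The meromorphic section $\tau=\ev^*s_1/P$ generates $\ev^*\LL$ over $Q^\circ\times\DD$ and over $\{|t|>\frac12\}$. Every irreducible divisor of $Q\times\DD$ meets one of these two sets. So $\tau$ generates $\ev^*\LL$ on $\Omega$, and the functions $\sigma_i=\ev^*s_i/\tau$ extend holomorphically to $Q\times\DD$.

Let $\theta:(\C,0)\to(Q,q)$ be a curve germ meeting $Q^\circ$, and put $\varphi_\theta(s,t)=\ev(\theta(s),t)$. Near the origin we have $\varphi_\theta^{-1}(W)\subset\{0\}$ and $\varphi_\theta^*h\ne0$. The pullback of $\tau$ generates $(\varphi_\theta^*\LL)^{\vee\vee}$ away from the origin, and so also at the origin. Therefore
\begin{equation}\label{eq:based}
\varphi_\theta\text{ is based}\iff\sigma_1(q,0)=\dots=\sigma_k(q,0)=0 .
\end{equation}
The curve $\{p=0\}$ lifts to $Q$ after a ramified change of the parameter $s$, and such a change keeps $\varphi$ based. So $o$ satisfies the $k$ equations in \eqref{eq:based}. Let $Q'$ be an irreducible component of their zero set. By Krull's theorem,
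\begin{equation}\label{eq:krull}
\dim Q'\ge\dim Q-k .
\end{equation}

For $q\in Q'$, the germ $\varphi_\theta$ is based. The minimality of $e$ gives $\ord_0(h\circ f_q)\ge e$. As there are only $e$ zeros in total, $h\circ f_q$ vanishes only at $t=0$. Moreover $f_q(0)\in Z$.

\textbf{Step 4: An upper bound for the dimension.} Replace $Q'$ by a nonempty smooth open subset which embeds in $\C\times\Pi$. The meromorphic lift $g:Q'\times\DD\dashrightarrow Y$ is holomorphic away from $Q'\times\{0\}$, and its indeterminacy locus has codimension at least two. After shrinking $Q'$ it is holomorphic, and
$$
g^*E_j=\nu_j\,(Q'\times\{0\})
$$
for integers $\nu_j\ge0$. Some $E_j\subset\mu^{-1}(Z)$ has $\nu_j\ge1$, and all $a(E_j)$ are positive. Hence $\sum\nu_ja(E_j)\ge a$.

Fix $q\in Q'$. The tangent vectors of $Q'$ at $q$ of the form $(0,\dot p)$ form a subspace $\Pi'\subset\Pi$ of dimension at least $\dim Q'-1$. A local equation of $E_j$ pulls back to $t^{\nu_j}$ times a unit. So differentiating $g$ along $(0,\dot p)$ gives a section of $g_q^*T_Y(-\log E)$, whose image under $d(\pi\circ\mu)$ is $\dot p$. Thus $\Pi'$ maps to zero in
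$$
\mathcal C=\operatorname{coker}\big(g_q^*T_Y(-\log E)\to\OO_\DD^{\,n}\big).
$$
Taking determinants and using \eqref{eq:disc}, we find that $\mathcal C$ has length $w+\sum\nu_ja(E_j)\ge w+a$.

The images in $\mathcal C$ of the polynomials of degree less than $i$ grow strictly with $i$ until they fill $\mathcal C$. As $m\ge w+a$, the image of $\Pi$ has dimension at least $w+a$. It follows that
$$
\dim Q'\le nm+1-w-a .
$$
Together with \eqref{eq:lower} and \eqref{eq:krull}, this gives $a\le k$.
\end{proof}

\begin{theorem}\label{thm:main}
Let $(X,\Delta)$ be a klt pair and $D$ a Weil divisor on $X$. Let $\eta$ be the generic point of an irreducible component of the locus where $D$ is not $\Q$-Cartier, and put $c=\codim\eta$. Then $\mld_\eta(X,\Delta)\le\lfloor\frac{c+1}2\rfloor$.
\end{theorem}

\begin{proof}
We may shrink $X$ around $\eta$. So we assume that $X$ is affine, that $Z=\overline{\{\eta\}}$ is the whole non-$\Q$-Cartier locus, and, by Lemma \ref{lem:shrink}, that $\mld_Z(X,\Delta)=\mld_\eta(X,\Delta)=:a$. Put
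$$
X^\pm=\Proj_X\bigoplus_{m\ge0}\OO_X(\pm mD),
$$
and let $D^\pm$ and $\Delta^\pm$ be the transforms of $D$ and $\Delta$. By Theorem \ref{thm:mmp}(2), the morphisms $X^\pm\to X$ are small, and $D^+$ and $-D^-$ are relatively ample. The pairs $(X^\pm,\Delta^\pm)$ are klt and crepant over $(X,\Delta)$. Both morphisms are isomorphisms over $X\setminus Z$. By Zariski's main theorem, all their fibres over $Z$ have positive dimension. Let $d$ be the dimension of the fibre of $X^+$ over $\eta$.

\textbf{Step 1: $a\le c-d$.} The preimage of $Z$ in $X^+$ has an irreducible component $F$ of codimension $c-d$, and $c-d\ge2$ by smallness. Choose a system of parameters at the generic point of $F$. On a suitable affine open set $U\subset X^+$ meeting $F$, these $c-d$ functions have common zero set $F\cap U$.

We apply Proposition \ref{prop:count} to $U$, the subset $F\cap U$, the sheaf $\OO_U$ and these functions. The germs given by Theorem \ref{thm:germ} at a point of $F\cap U$ are based. Hence
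$$
a\le\mld_{F\cap U}(U,\Delta^+)\le c-d .
$$

\textbf{Step 2: $a\le d+1$.} Choose $m>0$ such that $mD^+$ and $mD^-$ are Cartier and $mD^+$ is very ample over $X$. Put $\LL=\OO_X(mD)$. By smallness, $\LL$ has the same sections as $\OO_{X^+}(mD^+)$ and $\OO_{X^-}(mD^-)$.

Let $z\in Z$ be a general closed point. Then $d+1$ general sections of $\LL$ have no common zero on the fibre of $X^+$ over $z$. After shrinking $X$ around $z$ they have no common zero on $X^+$, so they generate $\LL$ on $X\setminus Z$.

On $X^-$, the divisor $mD^-$ has negative degree on every contracted curve, so all its sections vanish along such a curve. Let $x^-$ be a point of one. The preimage $W^-\subset X^-$ of $Z\cup\Sing X$ has codimension at least two. Given $0\neq h\in\OO(X)$, Theorem \ref{thm:germ} provides a germ $\varphi^-:(\C^2,0)\to(X^-,x^-)$ which meets $W^-$ only at the origin and on which $h$ does not vanish identically. Let $\varphi$ be its composite with $X^-\to X$. The line bundles $(\varphi^*\LL)^{\vee\vee}$ and $(\varphi^-)^*\OO(mD^-)$ are identified away from the origin, and hence everywhere. So $\varphi$ is based, and Proposition \ref{prop:count} gives $a\le d+1$.

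The integers $c-d$ and $d+1$ add up to $c+1$, so the smaller one is at most $\lfloor\frac{c+1}2\rfloor$.
\end{proof}

\begin{theorem}\label{thm:criterion}
Let $(X,\Delta)$ be a klt pair such that $\mld_\eta(X,\Delta)>\lfloor\frac{\codim\eta+1}2\rfloor$ for every $\eta\in\Sing X$ of codimension at least three. Then every variety \'etale over $X$ is $\Q$-factorial.
\end{theorem}

\begin{proof}
The hypothesis is preserved by \'etale base change, so it suffices to treat $X$. Suppose that some Weil divisor is not $\Q$-Cartier, and take $\eta$ as in Theorem \ref{thm:main}. Then $\eta$ is a singular point. Its codimension is at least three, since $d\ge1$ and $c-d\ge2$ in the proof above. This contradicts Theorem \ref{thm:main}.
\end{proof}

\section{Applications}

We first show that the bound cannot be lowered, and then derive the two consequences mentioned in the introduction.

\begin{example}[Sharpness]\label{ex:sharp}
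Let $b\ge2$. Let $V$ be either $\PP^{b-1}\times\PP^{b-1}$ or a smooth divisor of bidegree $(1,1)$ in $\PP^b\times\PP^b$, and put $L=\OO_V(1,1)$. In both cases $V$ has Picard number two and $-K_V\sim bL$. The cone over $(V,L)$ has an isolated singularity with class group $\Z$ and minimal log discrepancy $b$. Its dimension $c$ is $2b-1$ or $2b$, so $b=\lfloor\frac{c+1}2\rfloor$. Thus Theorem \ref{thm:main} is sharp for every $c\ge3$.
\end{example}

\begin{corollary}[Links]
Let $x\in X$ be an isolated klt singularity of dimension $n\ge3$, with link $N$. If $\mld_x(X)>\lfloor\frac{n+1}2\rfloor$, then $H^2(N,\Q)=0$.
\end{corollary}

\begin{proof}
The singularity is rational, so $H^2(N,\Z)$ is the class group of the analytic local ring \cite[Satz 6.1]{Fle81}. As the singularity is isolated, every class comes from an \'etale neighbourhood of $x$, by Elkik's algebraization theorem \cite{Elk73}. It is torsion by Theorem \ref{thm:criterion}.
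\end{proof}

\begin{corollary}[Log Fano pairs of large index]
Let $(V,\Delta_V)$ be a projective klt pair of dimension $n\ge1$. Suppose that $-(K_V+\Delta_V)\sim_\Q rL$ for an ample Cartier divisor $L$ and a rational number $r>\lfloor\frac n2\rfloor+1$. Then $V$ has Picard number one.
\end{corollary}

\begin{proof}
Let $(X,\Delta)$ be the cone over $(V,\Delta_V)$ with respect to $L$, with vertex $x$. It is klt. The total space $T$ of $L^{-1}$ maps to $X$ and contracts the zero section $V_0$, which is Cartier and has $a(V_0)=r$. The pair formed by $T$, $V_0$ and the transform of $\Delta$ is plt. Hence $a(F)\ge r\ord_F(V_0)\ge r$ for every divisor $F$ centred at $x$, and $\mld_x(X,\Delta)=r$.

A Cartier divisor on $V$ whose class is not proportional to $L$ would give a Weil divisor on $X$ which is Cartier away from $x$ and not $\Q$-Cartier at $x$. Theorem \ref{thm:main}, with $c=n+1$, rules this out.
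\end{proof}

\end{document}
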